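\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{nots}[thm]{Notation}
\newtheorem{examp}[thm]{Example}

\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Zz}{\mathcal Z}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Gg}{\mathcal G}
\newcommand{\fF}{\mathfrak F}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\ot}{\otimes}

\title[Superpositions, generators and nuclear dimension]{Superpositions and generators in $C^*$-algebras\\ of finite nuclear dimension}
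\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L05, 46L85}
\keywords{nuclear dimension, generator problem, Kolmogorov superposition, real rank}

\begin{document}

\begin{abstract}
\noindent
We show that a separable $C^*$-algebra of nuclear dimension at most $n$ is the sum, as a vector space and without taking closures, of $n+1$ singly generated subalgebras of decomposition rank at most one. This is a noncommutative form of the superposition theorem of Kolmogorov and Ostrand, and it needs neither simplicity nor the UCT. In particular $n+1$ elements generate the algebra, and this bound is optimal. In real rank zero the summands can be taken to be AF, so every Kirchberg algebra is the sum of two AF subalgebras. The same method shows that nuclear dimension dominates real rank. Simplicity and nuclearity are no substitute for the dimension hypothesis: the least number of generators of a simple AH algebra can be any of $2,3,\ldots,\infty$. This answers the generator problem for simple $C^*$-algebras in the negative.
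\end{abstract}

\maketitle

\section*{Introduction}

\noindent
Winter and Zacharias introduced nuclear dimension in \cite{WZ} as a covering dimension that would serve finite and infinite $C^*$-algebras alike. Its values are by now well understood in many situations. For separable, simple, nuclear, nonelementary $C^*$-algebras it is finite precisely in the $\Zz$-stable case, and then it is at most one; see \cite{Win:pure}, \cite{CETWW} and the account in \cite{STW}. The equivalence with strict comparison has recently been completed in \cite{OAI:Cuntz} and in \cite{EHSSTW}, \cite{Thi:ranks}. The bound one has been extended to all separable nuclear $\Zz$-stable algebras in \cite{OAI:dim}, and to uniform Roe algebras of spaces with property A in \cite{GLZZ}.

Much less is known about what a finite value says about the structure of the algebra itself. The definition is local: it provides finite-dimensional approximations for one finite set at a time, and the approximations for different finite sets are unrelated. Global descriptions, such as inductive limit models, have mostly been obtained through classification. They then require the Universal Coefficient Theorem (UCT) and strong restrictions on the ideals.

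The commutative theory suggests what to look for. A compact metrizable space $X$ of dimension $n$ embeds in $\R^{2n+1}$ by the theorem of Menger and N\"obeling, so $C(X)$ is generated by $n+1$ elements. The superposition theorem of Kolmogorov \cite{Kol} and Ostrand \cite{Ost} says much more: $C(X)$ is the algebraic sum of $2n+1$ subalgebras with at most one-dimensional spectrum. Versions with dendrites in place of intervals were studied by Sternfeld \cite{Ste}.

Our main result, Theorem~\ref{main}, is that both statements have counterparts for arbitrary separable $C^*$-algebras. If $\dimnuc A\le n$, there are $x_0,\ldots,x_n\in A$ with
\[
A=C^*(x_0)+\ldots+C^*(x_n),
\]
and each summand has decomposition rank at most one. Up to a unit, the summands are quotients of inductive limits of very simple subhomogeneous algebras, which we call trees. If $A$ has real rank zero, they can be chosen to be AF. Thus every Kirchberg algebra, whether or not it satisfies the UCT, is the sum of two AF subalgebras. The closest earlier statement we know is local: Jaime and Willett \cite{JW} show that in nuclear dimension one and real rank zero, a finite set can be approximately split between two finite-dimensional subalgebras which depend on that set. Our method also gives $\mathrm{rr}\,A\le\dimnuc A$ for every $C^*$-algebra (Theorem~\ref{rr}), so the real rank of \cite{BP} is a lower bound for nuclear dimension.

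The question of how many generators a $C^*$-algebra needs goes back at least to Olsen and Zame \cite{OZ}. Thiel and Winter \cite{TW} proved that unital separable $\Zz$-stable algebras are singly generated, and Thiel \cite{Thi:gr}, \cite{Thi:grsh} computed the generator rank of subhomogeneous algebras. The generator problem asks whether every simple separable unital $C^*$-algebra is singly generated, cf.\ \cite{TW} and \cite{STW}. Li, Niu and Ruzicka \cite{LNR} recently confirmed this for Villadsen's algebras of the first type. We show in Theorem~\ref{simple} that the answer is negative in general, and that every finite or infinite number of generators is needed by some simple AH algebra. The algebras, and the Euler class obstruction we use, are those of Villadsen \cite{Vil}; our contribution here is only the short argument that applies them to generators.

The proof of the main theorem follows Kolmogorov in using the same $n+1$ colours at all scales. For this, a new approximation has to absorb what has already been built in the same colour. In dynamics one does so by enlarging new tiles to unions of old ones, as in the proof of hyperfiniteness from finite Borel asymptotic dimension in \cite{CJMST}. Here we need a projection in the new matrix algebra which cuts off its boundary and commutes with the old subalgebra. We obtain it from Lin's theorem on almost commuting matrices, in the spirit of Eilers, Loring and Pedersen \cite{ELP}.

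We do not settle the UCT problem, which remains the main open question about algebras of finite nuclear dimension. Our decomposition gives no control over the intersections of the summands, and this is what a Mayer--Vietoris argument as in \cite{WY} would need.

Section~\ref{approx} records an intertwining relation for order zero approximations. Trees are introduced in Section~\ref{trees}, and the cutting projections are constructed in Section~\ref{cuts}. The superposition theorem is proved in Section~\ref{super}. Sections~\ref{generators} and \ref{realrank} treat generators and real rank. Section~\ref{examples} contains examples, Section~\ref{villadsen} the simple algebras with many generators, and Section~\ref{outlook} some questions.

\section{Order zero approximations}\label{approx}

\noindent
We first fix notation, and then put the approximations behind nuclear dimension into the form in which we will use them.

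\begin{nots}
Let $\vphi:F\to A$ be a c.p.c.\ order zero map with $F$ unital. By \cite{WZ:oz} there is a unique $*$-homomorphism $C_0((0,1])\ot F\to A$ sending $\id\ot x$ to $\vphi(x)$, where $\id(t)=t$. We write $f(\vphi)(x)$ for the image of $f\ot x$. Thus
\[
f(\vphi)(x)\,g(\vphi)(y)=(fg)(\vphi)(xy)\quad\mbox{and}\quad f(\vphi)(1)=f(\vphi(1)).
\]

For a sequence of $C^*$-algebras $D_k$ we put $[D_k]:=\prod_k D_k/\bigoplus_k D_k$, and we regard $A$ as a subalgebra of $A_\infty:=[A]$. A sequence of c.p.c.\ order zero maps with unital domains induces such a map between the sequence algebras. Its functional calculus is computed termwise, as one checks on polynomials.
\end{nots}

Let $A$ be separable and unital with $\dimnuc A\le n$. By \cite[Proposition~3.2]{WZ} there are finite-dimensional algebras $F_k^{(i)}$ and c.p.c.\ maps
\[
A\xrightarrow{\ \psi_k^{(i)}\ }F_k^{(i)}\xrightarrow{\ \vphi_k^{(i)}\ }A\qquad(i=0,\ldots,n;\ k\in\N)
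\]
with the following properties. The maps $\vphi_k^{(i)}$ have order zero, $\sum_i\vphi_k^{(i)}\psi_k^{(i)}(a)\to a$ for all $a\in A$, and the induced maps $\psi^{(i)}:A\to\fF^{(i)}:=[F_k^{(i)}]$ have order zero. Let $\vphi^{(i)}:\fF^{(i)}\to A_\infty$ be induced by the $\vphi_k^{(i)}$, and put $s_i:=\psi^{(i)}(1)$.

The next statement is a variant of the multiplicative domain estimate \cite[Lemma~3.5]{KW}.

\begin{prop}\label{intertwine}
For $a\in A$, $x\in\fF^{(i)}$ and $f\in C_0((0,1])$ we have
\[
a\,\vphi^{(i)}\big(f(s_i)x\big)=\vphi^{(i)}\big(f(\psi^{(i)})(a)\,x\big).
\]
\end{prop}

\begin{proof}
Put $\fF:=\bigoplus_i\fF^{(i)}$, $\psi:=\bigoplus_i\psi^{(i)}$, $\vphi:=\sum_i\vphi^{(i)}$ and $s:=\psi(1)$. Then $\vphi\psi(a)=a$ for $a\in A$. The map $\omega:=\id^{1/2}(\psi)$ satisfies $\omega(a)^*\omega(b)=\psi(a^*b)$ and $\omega(1)=s^{1/2}$.

Equip the algebraic tensor product $\fF\odot A_\infty$ with the positive semidefinite form $\langle x\ot c,y\ot d\rangle:=c^*\vphi(x^*y)d$. For $v:=\omega(a^*)\ot1-s^{1/2}\ot a^*$ we get
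\[
\langle v,v\rangle=\vphi\psi(aa^*)-\vphi\psi(a)a^*-a\vphi\psi(a^*)+a\vphi\psi(1)a^*=0.
\]
By the Cauchy--Schwarz inequality $\langle v,y\ot1\rangle=0$ for all $y\in\fF$, that is, $\vphi(\omega(a)y)=a\vphi(s^{1/2}y)$. Taking $y=g(s_i)x$ proves the assertion for $f=\id^{1/2}g$ with $g\in C_0((0,1])$. Such functions are dense.
\end{proof}

\section{Trees}\label{trees}

\noindent
In this section we introduce our building blocks. We then show that their images in algebras of real rank zero are approximately finite-dimensional.

\begin{defin}
Let $B$ be a unital $C^*$-algebra, $F$ a finite-dimensional one (possibly zero), and $\rho:B\to F$ a unital $*$-homomorphism. We say that
\[
B\cup_\rho F:=\{(b,f)\in B\oplus C([0,1],F)\mid f(0)=\rho(b)\}
\]
arises from $B$ by \emph{attaching a branch}. It contains $B$ via the map $\iota$ which sends $b$ to the pair consisting of $b$ and the constant function $\rho(b)$.

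A \emph{tree} is a $C^*$-algebra obtained from $\C$ by attaching finitely many branches in succession. A \emph{dendrite algebra} is the inductive limit of a sequence $\C=B^{(0)}\subset B^{(1)}\subset\ldots$ in which each term arises from the previous one by attaching a branch.
\end{defin}

\begin{rems}\label{basic}
(i) The algebra $B\cup_\rho F$ is the vector space direct sum of $\iota(B)$ and the ideal $C_0((0,1],F)$. Hence a unital $*$-homomorphism $B\cup_\rho F\to A$ is the same as a unital $*$-homomorphism $\theta:B\to A$ together with a $*$-homomorphism $\Pi:C_0((0,1],F)\to A$ such that
\begin{equation}\label{compatible}
\theta(b)\Pi(g)=\Pi(\rho(b)g)\qquad(b\in B,\ g\in C_0((0,1],F)).
\end{equation}

(ii) The irreducible representations of $B\cup_\rho F$ are those of the quotient $B$, and the evaluations at points of $(0,1]$ followed by an irreducible representation of $F$. In particular, trees are subhomogeneous.

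(iii) Every tree is a one-dimensional NCCW complex, that is, of the form
\[
\{(e,g)\in E_0\oplus C([0,1],E_1)\mid g(0)=\alpha_0(e),\ g(1)=\alpha_1(e)\}
\]
with $E_0,E_1$ finite-dimensional and $\alpha_0,\alpha_1$ unital. Indeed, suppose $B$ has this form. After subdividing the interval at finitely many points, $\rho$ factors through $E_0$, and then $B\cup_\rho F$ has this form with $E_0\oplus F$ and $E_1\oplus F$.

Such complexes are semiprojective by \cite[Theorem~6.2.2]{ELP}. So if $B$ is a tree and the $D_k$ are unital, every unital $*$-homomorphism $B\to[D_k]$ is induced by unital $*$-homomorphisms $B\to D_k$, defined for large $k$. They also have decomposition rank at most one by \cite{Win:sub}. By \cite[Section~3]{KW} the same bound holds for dendrite algebras, for their quotients, and for ideals in these.

(iv) Every tree $B$ has a character $\chi$ and a point-norm continuous path $(H_u)_{u\in[0,1]}$ of unital endomorphisms with $H_0=\chi(\,\cdot\,)1$ and $H_1=\id_B$. This follows by induction, since the maps $(b,f)\mapsto(b,f(u\,\cdot\,))$ deform the identity of $B\cup_\rho F$ into a retraction onto $\iota(B)$.
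\end{rems}

\begin{lem}\label{rrzero}
Let $B$ be a tree and $R$ a unital $C^*$-algebra of real rank zero. Every unital $*$-homomorphism $B\to R$ is a point-norm limit of unital $*$-homomorphisms with finite-dimensional range.
\end{lem}

\begin{proof}
This is clear for $\C$. Suppose it holds for $B$ and all $R$. Consider a unital $*$-homomorphism $B\cup_\rho F\to R$, given by a pair $(\theta,\Pi)$ as in \ref{basic}(i).

Let $e^l_{pq}$ be matrix units for $F$. Let $\pi:F\to R^{**}$ be the supporting $*$-homomorphism of $\Pi$, so that $\Pi(g\ot x)=\Pi(g\ot1)\pi(x)$. Put $h_l:=\Pi(\id\ot e^l_{11})$ and $R_l:=\overline{h_lRh_l}$. The maps
\[
e^l_{pq}\ot d\mapsto\pi(e^l_{p1})\,d\,\pi(e^l_{1q})\qquad(d\in R_l)
\]
are $*$-homomorphisms from matrix algebras over the $R_l$ into $R$, with mutually orthogonal ranges. By \eqref{compatible}, left multiplication by $\theta(b)$ agrees with left multiplication by $\pi(\rho(b))$ on these ranges.

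Each $R_l$ has real rank zero \cite{BP}, so $h_l$ is a limit of positive contractions $h_l'\in R_l$ with finite spectrum. Define
\[
\Pi'(g\ot e^l_{pq}):=\pi(e^l_{p1})\,g(h_l')\,\pi(e^l_{1q}).
\]
Then $(\theta,\Pi')$ satisfies \eqref{compatible}, and $\Pi'\to\Pi$ pointwise as $h'_l\to h_l$. It therefore suffices to approximate the $*$-homomorphism given by $(\theta,\Pi')$.

The range of $\Pi'$ is finite-dimensional; let $Q$ be its unit. By \eqref{compatible}, $Q$ commutes with $\theta(B)$, and $Q\theta(B)$ lies in the range of $\Pi'$. Our $*$-homomorphism is thus the orthogonal sum of one with finite-dimensional range and of the map $(b,f)\mapsto(1-Q)\theta(b)$. The induction hypothesis applies to the latter, in the corner $(1-Q)R(1-Q)$.
\end{proof}

\section{Sharp cuts}\label{cuts}

\noindent
An order zero map into a sequence of matrix algebras fades out gradually. We show that on a tree it can instead be cut off by a projection, at a small cost in norm. The essential input is Lin's theorem \cite{Lin}; see also \cite{FR}.

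\begin{thm}[Lin]\label{lin}
For every $\eps>0$ there is $\delta>0$ such that any two self-adjoint contractions in a matrix algebra whose commutator has norm less than $\delta$ are within $\eps$ of two commuting self-adjoint matrices.
\end{thm}

As $\delta$ does not depend on the size of the matrices, the statement holds in all finite-dimensional $C^*$-algebras. For the rest of this section, $\fF=[F_k]$ with each $F_k$ finite-dimensional.

\begin{lem}\label{commutant}
If $s\in\fF$ is self-adjoint, then $\fF\cap\{s\}'$ has real rank zero.
\end{lem}

\begin{proof}
Let $x\in\fF\cap\{s\}'$ be self-adjoint and $\eps>0$. By Theorem~\ref{lin}, $x$ and $s$ lift to sequences of self-adjoint elements $x_k,s_k$ with $[x_k,s_k]=0$. Replace all eigenvalues of $x_k$ in $(-\eps,\eps)$ by $\eps$. The new sequence represents an invertible self-adjoint element of $\fF\cap\{s\}'$ within $2\eps$ of $x$.
\end{proof}

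\begin{prop}\label{cut}
Let $B$ be a tree, $\psi:B\to\fF$ a c.p.c.\ order zero map, and $s:=\psi(1)$. Let $0<\delta<\frac12$, and let $f\in C_0((0,1])$ vanish on $(0,\delta]$ and equal $1$ on $[2\delta,1]$. Then there is a projection $P\in\fF$ such that
\begin{equation}\label{Pcond}
f(s)P=P\quad\mbox{and}\quad\|(1-P)s\|\le2\delta,
\end{equation}
and such that $\sigma(b):=f(\psi)(b)P$ defines a unital $*$-homomorphism $\sigma:B\to P\fF P$.
\end{prop}

\begin{proof}
Let $\Psi:C_0((0,1],B)\to\fF$ be the $*$-homomorphism associated with $\psi$, and take $\chi$ and $(H_u)$ from \ref{basic}(iv). Then
\[
\sigma_0(b):=\chi(b)1+\Psi\big(t\mapsto H_{\min\{1,t/\delta\}}(b)-\chi(b)1\big)
\]
defines a unital $*$-homomorphism $\sigma_0:B\to\fF\cap\{s\}'$. Since $f$ vanishes on $(0,\delta]$, we have $\sigma_0(b)f(s)=f(\psi)(b)$. It is therefore enough to find a projection $P$ which satisfies \eqref{Pcond} and commutes with $\sigma_0(B)$.

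Let $\Gg\subset B$ be finite and $\eps>0$. By Lemmas~\ref{commutant} and \ref{rrzero} there is a finite-dimensional unital subalgebra $D\subset\fF\cap\{s\}'$ which contains $\sigma_0(\Gg)$ up to $\eps$. Lift the inclusion of $D$ to unital $*$-homomorphisms $D\to F_k$, for large $k$. Lift $s$ to positive contractions $s_k\in F_k$. After averaging over the unitary group of $D$, we may assume that $s_k$ commutes with the image of $D$. The spectral projections $1_{[2\delta,1]}(s_k)$ then represent a projection $P$ which commutes with $D$ and satisfies \eqref{Pcond}. In particular $\|[P,\sigma_0(b)]\|\le2\eps$ for $b\in\Gg$.

Finally we diagonalize. Fix a dense sequence $(b_j)$ in $B$, and fix lifts of $s$ and of all $\sigma_0(b_j)$. For each $m$ we have found a sequence of projections $(P_k^{(m)})_k$ and an index $k_m$ with the following property. For $k\ge k_m$, the projection $P_k^{(m)}$ satisfies \eqref{Pcond} and commutes with $\sigma_0(b_1),\ldots,\sigma_0(b_m)$ up to $1/m$, in terms of the fixed lifts. We may take $(k_m)$ strictly increasing. Put $P_k:=P_k^{(m)}$ for $k_m\le k<k_{m+1}$. Then $(P_k)$ represents the required projection.
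\end{proof}

\section{Superpositions}\label{super}

\noindent
We now show that each colour of an approximation can be attached as a new branch to any given tree in $A$, after a small perturbation of that tree. Iterating this yields the superposition theorem in the unital case.

\begin{prop}\label{attach}
Let $A$ be separable and unital with $\dimnuc A\le n$. For $i=0,\ldots,n$ let $B_i$ be a tree, $\theta_i:B_i\to A$ a unital $*$-homomorphism and $\Gg_i\subset B_i$ a finite set. Let $\Ff\subset A$ be finite and $\eps>0$.

Then there are trees $B_i'=B_i\cup_{\rho_i}G_i$, unital $*$-homomorphisms $\theta_i':B_i'\to A$ and c.p.c.\ maps $\mu_i:A\to G_i$ such that
\begin{enumerate}
\item $\|\theta_i'\iota(b)-\theta_i(b)\|<\eps$ for $b\in\Gg_i$ and $i=0,\ldots,n$;
\item $\big\|\sum_{i=0}^n\theta_i'(\id\ot\mu_i(a))-a\big\|<\eps$ for $a\in\Ff$.
\end{enumerate}
Here $\id\ot\mu_i(a)$ lies in the ideal $C_0((0,1],G_i)$ of $B_i'$.
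\end{prop}

\begin{proof}
Choose $0<\delta<\frac12$ with $5(n+1)\delta\|a\|<\eps$ for all $a\in\Ff$. Take approximations as in Section~\ref{approx}. We treat each $i$ separately and suppress it from the notation.

Apply Proposition~\ref{cut} to the order zero map $\psi\theta:B\to\fF$, noting that $\psi\theta(1)=s$ and $f(\psi\theta)=f(\psi)\theta$. We obtain $P$ and $\sigma:B\to P\fF P$. Lift $P$ to projections $P_k\in F_k$ and put $G_k:=P_kF_kP_k$, so that $[G_k]=P\fF P$. For $x\in P\fF P$ we have $f(s)x=x$, so Proposition~\ref{intertwine} gives
\[
\theta(b)\vphi(x)=\vphi\big(f(\psi)(\theta(b))\,x\big)=\vphi(\sigma(b)x).
\]
Multiply on the right by powers of $t:=\vphi(P)$, approximate by polynomials, and take adjoints. This yields
\begin{equation}\label{exact}
\theta(b)\,g(\vphi)(x)=g(\vphi)(\sigma(b)x)\quad\mbox{and}\quad g(\vphi)(x)\,\theta(b)=g(\vphi)(x\sigma(b))
\end{equation}
for $b\in B$, $x\in P\fF P$ and $g\in C_0((0,1])$. In particular $\theta(b)g(t)=g(\vphi)(\sigma(b))=g(t)\theta(b)$.

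We want these relations to hold exactly at a finite stage. We have no control over the algebras $G_k$, so we will only use semiprojectivity of the fixed algebra $B$. Let $E_k$ be the set of pairs $(a,y)\in A\oplus G_k$ such that
\[
a\,g(\vphi_k)(x)=g(\vphi_k)(yx)\quad\mbox{and}\quad g(\vphi_k)(x)\,a=g(\vphi_k)(xy)
\]
for all $x\in G_k$ and all $g\in C_0((0,1])$ vanishing on $(0,\delta]$. This is a $C^*$-subalgebra containing the unit $(1,P_k)$.

We claim that $(\theta(b),\sigma(b))\in[E_k]\subset A_\infty\oplus[G_k]$ for every $b\in B$. Let $(y_k)$ be a bounded lift of $\sigma(b)$ with $y_k\in G_k$, and put $t_k:=\vphi_k(P_k)$. Let $e\in C_0((0,1])$ be real-valued and equal to $1$ on $[\delta,1]$. Define
\[
a_k:=(1-e(t_k))\,\theta(b)\,(1-e(t_k))+(2e-e^2)(\vphi_k)(y_k).
\]
If $g$ vanishes on $(0,\delta]$, then $(1-e)g=0$ and $(2e-e^2)g=g$. Hence $(a_k,y_k)\in E_k$. By \eqref{exact}, the sequence $(a_k)$ represents
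\[
\theta(b)(1-e(t))^2+\theta(b)(2e-e^2)(t)=\theta(b).
\]
This proves the claim.

By \ref{basic}(iii) there are, for large $k$, unital $*$-homomorphisms $(\theta_k,\rho_k):B\to E_k$ with $\theta_k\to\theta$ pointwise. Let $\kappa(u):=(u-\delta)_+$, and define a $*$-homomorphism
\[
\Pi_k:C_0((0,1],G_k)\to A,\qquad\Pi_k(g\ot x):=(g\circ\kappa)(\vphi_k)(x).
\]
By the definition of $E_k$, the pair $(\theta_k,\Pi_k)$ satisfies \eqref{compatible} with respect to $\rho_k$. So it defines a unital $*$-homomorphism $\theta_k':B\cup_{\rho_k}G_k\to A$ with $\theta_k'\iota=\theta_k$. Condition (i) holds for large $k$.

Put $\mu_k:=P_k\psi_k(\,\cdot\,)P_k$. Since $\psi(a)\psi(a)^*\le\|a\|^2s^2$, it follows from \eqref{Pcond} that $\|(1-P)\psi(a)\|\le2\delta\|a\|$. Applying this to $a$ and $a^*$ gives $\|P\psi(a)P-\psi(a)\|\le4\delta\|a\|$. Also $\|\Pi_k(\id\ot x)-\vphi_k(x)\|\le\delta\|x\|$ for $x\in G_k$. Therefore
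\[
\limsup_k\big\|\theta_k'(\id\ot\mu_k(a))-\vphi_k\psi_k(a)\big\|\le5\delta\|a\|.
\]
Summing over $i$, we see that (ii) also holds for large $k$.
\end{proof}

\begin{thm}\label{superposition}
Let $A$ be separable and unital with $\dimnuc A\le n$. There are dendrite algebras $D_0,\ldots,D_n$ and unital $*$-homomorphisms $\Theta_i:D_i\to A$ with the following properties.
\begin{enumerate}
\item There are c.p.c.\ maps $\lambda_i^{(j)}:A\to D_i$ such that $\sum_i\Theta_i\lambda_i^{(j)}(a)\to a$ as $j\to\infty$, for every $a\in A$.
\item For every $a\in A$ and $\gamma>0$ there are $d_i\in D_i$ with $\|d_i\|\le(1+\gamma)\|a\|$ and $a=\sum_i\Theta_i(d_i)$.
\end{enumerate}
If $A$ has real rank zero, one can arrange in addition that each $\Theta_i(D_i)$ is an AF algebra.
\end{thm}

\begin{proof}
Let $(a_m)$ be dense in $A$. We construct trees $B_i^{(j)}$, unital $*$-homomorphisms $\theta_i^{(j)}:B_i^{(j)}\to A$ and c.p.c.\ maps $\lambda_i^{(j)}:A\to B_i^{(j)}$ by induction on $j$. Start with $B_i^{(0)}=\C$ and $\lambda_i^{(0)}=0$. We fix a dense sequence in each tree as soon as it is constructed.

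Suppose stage $j$ is complete. Choose a finite set $\Gg_i^{(j)}\subset B_i^{(j)}$ which contains $\Gg_i^{(j-1)}$, the elements $\lambda_i^{(j)}(a_m)$ for $m\le j$, and the first $j$ terms of the dense sequences in $B_i^{(0)},\ldots,B_i^{(j)}$. Choose $0<\eps_j\le\eps_{j-1}/2$. (Here $\Gg_i^{(-1)}=\emptyset$ and $\eps_{-1}=1$.) Apply Proposition~\ref{attach} to these data, with $\Ff=\{a_1,\ldots,a_{j+1}\}$ and tolerance $\eps_j$. Put $B_i^{(j+1)}:=B_i'$, $\theta_i^{(j+1)}:=\theta_i'$ and $\lambda_i^{(j+1)}:=\id\ot\mu_i(\,\cdot\,)$.

Let $D_i$ be the inductive limit of the $B_i^{(j)}$. By \ref{attach}(i), the sequence $(\theta_i^{(j)}(b))_j$ is Cauchy for every $b$ in the dense set $\bigcup_j\Gg_i^{(j)}$. The limit defines a unital $*$-homomorphism $\Theta_i:D_i\to A$ with
\begin{equation}\label{tail}
\|\Theta_i(b)-\theta_i^{(j)}(b)\|\le2\eps_j\qquad(b\in\Gg_i^{(j)}).
\end{equation}
Together with \ref{attach}(ii) this gives
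\[
\Big\|\sum_i\Theta_i\lambda_i^{(j)}(a_m)-a_m\Big\|\le\eps_{j-1}+2(n+1)\eps_j\qquad(m\le j),
\]
and (i) follows.

For (ii), let $0<\eta<1$. By (i) we can write $a=\sum_i\Theta_i(c_i)+a'$ with $\|c_i\|\le\|a\|$ and $\|a'\|\le\eta\|a\|$. Repeat this with $a'$ in place of $a$, and sum the resulting geometric series. We obtain $d_i$ of norm at most $\|a\|/(1-\eta)$, which suffices for small $\eta$.

Now let $A$ have real rank zero. The conclusions of Proposition~\ref{attach} are finitely many strict inequalities. So by Lemma~\ref{rrzero} we may assume at each stage that $C_i^{(j)}:=\theta_i^{(j)}(B_i^{(j)})$ is finite-dimensional. Include in $\Gg_i^{(j)}$ preimages of a system of matrix units for $C_i^{(j)}$. By the stability of matrix units \cite[Section~2]{Bra}, we can choose $\eps_j$ so small that the following holds. Whenever a $C^*$-subalgebra of $A$ contains these matrix units up to $2\eps_j$, there is a $*$-homomorphism from $C_i^{(j)}$ into it at distance at most $2^{-j}$ from the inclusion.

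By \eqref{tail} this applies to $\Theta_i(D_i)$. Hence $\Theta_i(D_i)$ has a finite-dimensional subalgebra which contains $\Theta_i(b)$ up to $2\eps_j+2^{-j}\|b\|$ for every $b\in\Gg_i^{(j)}$. The sets $\Gg_i^{(j)}$ increase and have dense union, so $\Theta_i(D_i)$ is AF by \cite[Theorem~2.2]{Bra}.
\end{proof}

\begin{rem}\label{converse}
Property (i) characterizes finiteness of nuclear dimension. Indeed, suppose it holds for some dendrite algebras $D_0,\ldots,D_n$. Each $D_i$ has approximations with two colours by \ref{basic}(iii). Inserting these between $\lambda_i^{(j)}$ and $\Theta_i$ shows that $\dimnuc A\le2n+1$.
\end{rem}

\section{Generators}\label{generators}

\noindent
A dendrite embeds in the plane, because a short new branch can always be drawn so as to miss the old ones. We use the same idea to find a single generator for a dendrite algebra, and then deduce the main theorem.

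\begin{defin}
Let $B$ be a tree. An element $x\in B$ is \emph{planar} if
\begin{enumerate}
\item $1$ and $\pi(x)$ generate $\pi(B)$ for every irreducible representation $\pi$ of $B$;
\item the map $\pi\mapsto\Tr\,\pi(x)$ is injective on the spectrum of $B$, and its range is contained in a finite union of line segments in $\C$.
\end{enumerate}
\end{defin}

If $x$ is planar, irreducible representations of $B$ remain irreducible on $C^*(1,x)$, and inequivalent ones remain inequivalent. So $C^*(1,x)=B$ by the Stone--Weierstrass theorem for type I algebras \cite[11.1.6]{Dix}.

\begin{lem}\label{whisker}
Let $B$ be a tree, $x\in B$ planar and $\eps>0$. Then every $B\cup_\rho F$ contains a planar element $x'$ with $\|x'-\iota(x)\|<\eps$.
\end{lem}

\begin{proof}
Write $F=\bigoplus_lM_{r_l}$ and $\rho(x)=(m_l)_l$. Let $S$ be a finite union of segments containing all $\Tr\,\pi(x)$.

Call $m\in M_r$ irreducible if $C^*(1,m)=M_r$. This means that the words of length at most $r^2$ in $m$ and $m^*$ span $M_r$, and it holds for the truncated shift. So the matrices that are not irreducible form the zero set of a nonzero real polynomial. We can therefore choose $y_l\in M_{r_l}$ such that $m_l+y_l$ is irreducible, $\Tr\,y_l\ne0$, and the lines
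\[
L_l:=\Tr\,m_l+\R\cdot\Tr\,y_l
\]
are parallel neither to each other nor to any nondegenerate segment of $S$.

The matrix $m_l+ty_l$ is then irreducible for all but finitely many real $t$. Moreover, $L_l$ meets $S$ and the other lines in finitely many points. So for small $t_0>0$ the matrices $m_l+ty_l$ with $0<t\le t_0$ are irreducible, and their traces are pairwise distinct and lie outside $S$. By \ref{basic}(ii), the element $x':=\iota(x)+t_0\,\id\ot(y_l)_l$ is planar. It is within $\eps$ of $\iota(x)$ if $t_0$ is small enough.
\end{proof}

\begin{prop}\label{single}
Every dendrite algebra $D$ contains an element $x$ with $D=C^*(1,x)$.
\end{prop}

\begin{proof}
Write $D=\overline{\bigcup_jB^{(j)}}$. Choose finite sets $\Gg^{(j)}\subset B^{(j)}$ which increase and have dense union. The element $x_0=0$ is planar in $B^{(0)}=\C$. Suppose that $x_j\in B^{(j)}$ is planar. It generates $B^{(j)}$ together with the unit, so there is $0<\eps_j\le\eps_{j-1}/2$ (with $\eps_{-1}=1$) such that $C^*(1,y)$ contains $\Gg^{(j)}$ up to $2^{-j}$ whenever $y\in D$ and $\|y-x_j\|\le2\eps_j$. By Lemma~\ref{whisker} there is a planar $x_{j+1}\in B^{(j+1)}$ within $\eps_j$ of $x_j$. The limit $x$ of the $x_j$ is within $2\eps_j$ of $x_j$ for all $j$, so $C^*(1,x)=D$.
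\end{proof}

\begin{thm}\label{main}
Let $A$ be a separable $C^*$-algebra with $\dimnuc A\le n$. Then there are $x_0,\ldots,x_n\in A$ such that
\[
A=C^*(x_0)+\ldots+C^*(x_n)
\]
and each $C^*(x_i)$ has decomposition rank at most one. In particular, $A$ is generated by $n+1$ elements. If $A$ has real rank zero, the $C^*(x_i)$ can be chosen to be AF.
\end{thm}

\begin{proof}
Let $A^+$ be obtained by adjoining a new unit to $A$, and let $\chi:A^+\to\C$ be the character with kernel $A$. By \cite[Proposition~2.3 and Remark~2.11]{WZ} we have $\dimnuc A^+\le n$. If $A$ has real rank zero, so does $A^+$.

Apply Theorem~\ref{superposition} to $A^+$. By Proposition~\ref{single} there are $y_i\in A^+$ with $\Theta_i(D_i)=C^*(1,y_i)$. Put $x_i:=y_i-\chi(y_i)1\in A$. Then $\Theta_i(D_i)=\C1+C^*(x_i)$, and $C^*(x_i)=A\cap\Theta_i(D_i)$ is an ideal of $\Theta_i(D_i)$. It has decomposition rank at most one by \ref{basic}(iii), and it is AF if $\Theta_i(D_i)$ is.

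By \ref{superposition}(ii), every $a\in A$ can be written as $\sum_i(c_i1+b_i)$ with $c_i\in\C$ and $b_i\in C^*(x_i)$. Applying $\chi$ gives $\sum_ic_i=0$, so $a=\sum_ib_i$.
\end{proof}

\section{Real rank}\label{realrank}

\noindent
A single application of Proposition~\ref{attach} compares nuclear dimension with the real rank of Brown and Pedersen \cite{BP}. Recall that a unital $C^*$-algebra has $\mathrm{rr}\,A\le n$ if the self-adjoint tuples $(a_0,\ldots,a_n)$ with $\sum_ia_i^2$ invertible are dense among all self-adjoint tuples. For a nonunital algebra one passes to the unitization.

\begin{thm}\label{rr}
For every $C^*$-algebra $A$ we have $\mathrm{rr}\,A\le\dimnuc A$.
\end{thm}

\begin{proof}
Let $\dimnuc A=n<\infty$. By \cite[Remark~2.11]{WZ} we may assume that $A$ is unital. Let $a_0,\ldots,a_n$ be self-adjoint contractions and $0<\eps<\frac14$. By \cite[Proposition~2.6]{WZ} we may also assume that $A$ is separable.

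The algebra $C([0,1])$ is a tree. Let $b\in C([0,1])$ be given by $b(u)=2u-1$, and let $\theta_i:C([0,1])\to A$ be the unital $*$-homomorphism with $\theta_i(b)=a_i$. Apply Proposition~\ref{attach} with $\Gg_i=\{b\}$ and $\Ff=\{1\}$.

Since $G_i$ is finite-dimensional, there are self-adjoint $w_i\in G_i$ with $\|w_i\|<\eps$ and a constant $c>0$ such that $(\rho_i(b)+w_i)^2\ge c1_{G_i}$ for all $i$. Put $\gamma:=\frac1{4(n+1)}$, $g(u):=\min\{1,u/\gamma\}$ and
\[
b_i:=\iota(b)+g\ot w_i\in B_i'.
\]
On the part $[\gamma,1]$ of the new branch, $b_i$ has the constant value $\rho_i(b)+w_i$. As $\mu_i(1)\le1_{G_i}$, it follows that
\[
b_i^2\ge c\,(\id-\gamma)_+\ot1_{G_i}\ge c\,\big(\id\ot\mu_i(1)-\gamma1\big).
\]
The elements $a_i':=\theta_i'(b_i)$ are self-adjoint and satisfy $\|a_i'-a_i\|<2\eps$. Moreover,
\[
\sum_i(a_i')^2\ge c\Big(\sum_i\theta_i'(\id\ot\mu_i(1))-(n+1)\gamma\Big)\ge c\,\Big(1-\eps-\frac14\Big)\ge\frac c2.\qedhere
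\]
\end{proof}

\section{Examples}\label{examples}

\noindent
We check that our bounds are sharp, and spell out the results for some familiar classes.

\begin{examp}
Let $n\ge1$, and let $X$ be the $n$-skeleton of the $(2n+2)$-simplex. By the van Kampen--Flores theorem \cite[Section~5.1]{Mat}, $X$ does not embed in $\R^{2n}=\C^n$. So $C(X)$ has nuclear dimension $n$ and is not generated by $n$ elements. Hence the number $n+1$ in Theorem~\ref{main} cannot be lowered. Theorem~\ref{rr} is sharp as well, since $\mathrm{rr}\,C(X)=\dim X$ by \cite{BP}.
\end{examp}

\begin{examp}\label{kirchberg}
Kirchberg algebras have real rank zero \cite{Zha} and nuclear dimension one \cite{BBSTWW}. By Theorem~\ref{main}, every Kirchberg algebra is of the form $B_0+B_1$ for two AF subalgebras $B_0$ and $B_1$. The same holds for the irrational rotation algebras.

Every separable nuclear $C^*$-algebra is $KK$-equivalent to a Kirchberg algebra \cite[Proposition~8.4.5]{Ror}. So all separable nuclear $C^*$-algebras satisfy the UCT as soon as this is true of those which are sums of two AF subalgebras.
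\end{examp}

\begin{examp}
By \cite[Theorem~1.2]{OAI:dim}, $\dimnuc(A\ot\Zz)\le1$ for every separable nuclear $C^*$-algebra $A$. Consequently $A\ot\Zz$ has real rank at most one, and it is the sum of two singly generated subalgebras of decomposition rank at most one. No assumption is made on units, ideals or traces. This example is the only place where we use a result of \cite{OAI:dim}.
\end{examp}

\section{Villadsen algebras}\label{villadsen}

\noindent
In this section we show that finite generation can fail once the dimension hypothesis is dropped, even for simple AH algebras. We use the construction of \cite{Vil}.

We define compact connected manifolds $X_j$, complex vector bundles $\xi_j$ of rank $r_j$ over $X_j$, and algebras $A_j:=\Gamma(\mathrm{End}\,\xi_j)$. Let $X_1$ be a point and $r_1=1$. Given $X_j$, choose a nonempty finite set $Z_j\subset X_j$ whose image in $X_i$ is $\frac1j$-dense for each $i\le j$. Put $s_j:=r_j|Z_j|$, and choose an integer $m_j\ge1$. With $\eta_j$ the tautological line bundle over $\C P^{m_j}$, and omitting pullbacks from the notation, set
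\[
X_{j+1}:=X_j\times\C P^{m_j},\qquad\xi_{j+1}:=\xi_j\oplus\bigoplus_{z\in Z_j}\xi_j|_z\ot\eta_j\cong\xi_j\oplus\eta_j^{\oplus s_j}.
\]
The connecting map $A_j\to A_{j+1}$ is $f\mapsto f\oplus\bigoplus_{z\in Z_j}f(z)\ot1$. It is unital and injective. Let $V$ be the inductive limit.

For $l>j$ we have
\[
\xi_l\cong\xi_j\oplus\bigoplus_{i=j}^{l-1}\eta_i^{\oplus s_i},
\]
and the image of $f\in A_j$ in $A_l$ leaves the first summand invariant and acts on it as $f$. If $f\ne0$, then for large $l$ this image is nonzero at some point of $Z_l$. The image of $f$ in $A_{l+1}$ then vanishes nowhere, so it is full. Hence $V$ is simple.

\begin{prop}\label{obstruction}
Let $j,k\ge1$, and suppose that $m_i\ge kr_js_i$ for all $i\ge j$. Then $V$ is not generated by the unit and $k$ self-adjoint elements.
\end{prop}

\begin{proof}
For $l>j$ let $e_l\in A_l$ be the projection onto the summand $\xi_j$ of $\xi_l$. By compactness there is a finite set $\mathcal Y\subset A_{j+1}$ such that
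\begin{equation}\label{offdiag}
\max_{y\in\mathcal Y}\big\|\big((1-e_{j+1})\,y\,e_{j+1}\big)(x)\big\|>1\qquad\mbox{for all }x\in X_{j+1}.
\end{equation}
Suppose that $V$ is generated by the unit and $k$ self-adjoint elements. Approximate the elements of $\mathcal Y$ by polynomials in these generators, and then approximate the generators in a building block. We obtain $l>j$ and self-adjoint $b_1,\ldots,b_k\in A_l$ such that every $y\in\mathcal Y$ is within $\frac12$ of $C^*(1,b_1,\ldots,b_k)$.

Fix a point $x_0\in X_j$, and let $Y:=\{x_0\}\times\prod_{i=j}^{l-1}\C P^{m_i}\subset X_l$. Over $Y$ the bundle $\xi_j$ is trivial. So the tuple $((1-e_l)b_\nu e_l)_{\nu=1}^k$ restricts to a section over $Y$ of
\[
\bigoplus_{i=j}^{l-1}\eta_i^{\oplus kr_js_i}.
\]
The Euler class of this bundle is $\prod_ic_1(\eta_i)^{kr_js_i}$. It is nonzero, because $kr_js_i\le m_i$ for all $i$. Hence the section vanishes at some point $x\in Y$.

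As the $b_\nu$ are self-adjoint, $e_l(x)$ commutes with all $b_\nu(x)$. Thus $((1-e_l)ce_l)(x)=0$ for every $c\in C^*(1,b_1,\ldots,b_k)$, and so $\|((1-e_l)ye_l)(x)\|\le\frac12$ for every $y\in\mathcal Y$. But $y$ acts on the summand $\xi_{j+1}$ of $\xi_l$ by its value at the image of $x$ in $X_{j+1}$. This contradicts \eqref{offdiag}.
\end{proof}

For the upper bound we use Thiel's generator rank $\mathrm{gr}$. A separable $C^*$-algebra with $\mathrm{gr}\,A\le q$ is generated by $q+1$ self-adjoint elements, and this bound on $\mathrm{gr}$ passes to inductive limits \cite{Thi:gr}. For $r\ge2$, an $r$-homogeneous $C^*$-algebra with compact metrizable spectrum $X$ has generator rank $\lceil(\dim X+1)/(2r-2)\rceil$ by \cite{Thi:grsh}.

\begin{thm}\label{simple}
For every $m\in\{2,3,\ldots\}\cup\{\infty\}$ there is a simple, separable, unital AH algebra whose least number of generators is $m$.
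\end{thm}

\begin{proof}
For $m=\infty$ take $m_i:=ir_is_i$. Proposition~\ref{obstruction} applies for every $k$, with $j=k$. So $V$ is not finitely generated.

For finite $m$ put $k:=2m-2$ and $m_i:=ks_i$. By Proposition~\ref{obstruction} with $j=1$, the algebra $V$ is not generated by $m-1$ elements. On the other hand,
\[
\dim X_l=2k\sum_{i<l}s_i=2k(r_l-1),
\]
so $\mathrm{gr}\,A_l=k+1$ for $l\ge2$. Hence $V$ is generated by $k+2=2m$ self-adjoint elements, and therefore by $m$ elements.
\end{proof}

\section{Outlook. Open problems.}\label{outlook}

\noindent
We end with some questions raised by our results.

Theorem~\ref{main} produces $2n+2$ self-adjoint generators, whereas a generic tuple of $2n+1$ real functions suffices in the commutative case.

\begin{question}
Let $A$ be separable with $\dimnuc A\le n$, where $n\ge1$. Does a generic tuple of $2n+1$ self-adjoint elements generate $A$?
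\end{question}

The converse in Remark~\ref{converse} uses the completely positive maps $\lambda_i^{(j)}$. We do not know whether the algebraic decomposition alone is enough.

\begin{question}
Suppose that a separable nuclear $C^*$-algebra is the sum of finitely many subalgebras of decomposition rank at most one. Is its nuclear dimension finite?
\end{question}

Finally, the two AF subalgebras in Example~\ref{kirchberg} are built side by side, with no relation imposed between them. By the work of Willett and Yu \cite{WY}, the UCT follows from local decompositions into two finite-dimensional subalgebras if their approximate intersection is also finite-dimensional.

\begin{prob}
For which Kirchberg algebras can the AF subalgebras $B_0$ and $B_1$ be chosen so that $B_0\cap B_1$ is AF and the decomposition $A=B_0+B_1$ gives rise to a Mayer--Vietoris sequence in $KK$-theory?
\end{prob}

\end{document}
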